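\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\usepackage[shortlabels]{enumitem}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{thm-restate}
\usepackage[hidelinks]{hyperref}
\setlist{leftmargin=11mm,itemsep=1mm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\N}{\mathbb N}
\newcommand{\mc}{\mathcal}
\newcounter{claimno}
\newcommand{\claim}[1]{\par\medskip\refstepcounter{claimno}\noindent(\theclaimno)~{\itshape #1}\par\medskip}

\title{Excluding a subgraph from Ramsey graphs is undecidable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that there is a bipartite graph $B$ for which no algorithm can decide, given a graph $F$, whether some graph with no subgraph isomorphic to $B$ has a monochromatic copy of $F$ in every $2$-coloring of its edges. The same is true for each larger number of colors, and deciding whether such graphs exist for all finite numbers of colors is $\Pi^0_2$-complete. Thus, in contrast with vertex colorings, the unavoidable subgraphs of Ramsey graphs have no effective description. We deduce that a problem of Erd\H{o}s and Hajnal, which asks for the pairs $(B,F)$ that distinguish finitely many colors from countably many, has no effective solution.
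\end{abstract}

\maketitle

\section{Introduction}

Graphs are finite and simple unless we say otherwise. We write $\N=\{1,2,\ldots\}$ and $[n]=\{1,\ldots,n\}$. A \textit{copy} of $F$ in $G$ is a subgraph isomorphic to $F$, not necessarily induced, and a graph with no copy of $B$ is \textit{$B$-free}. The notation $G\to(F)_r$ means that every $r$-coloring of $E(G)$ has a monochromatic copy of $F$.

Ramsey's theorem provides such a graph $G$ for all $F$ and $r$, namely a large complete graph. It is a classical fact that large complete subgraphs are not needed:

\begin{theorem}[Folkman \cite{Folkman} for $r=2$; Ne\v{s}et\v{r}il, R\"odl \cite{NRclique}]\label{thm:folkman}
For all $r,t\in\N$ and every $K_t$-free graph $F$, there is a $K_t$-free graph $G$ with $G\to(F)_r$.
\end{theorem}

Let us say that $B$ is \textit{avoidable for $F$} if for every $r\in\N$ there is a $B$-free graph $G$ with $G\to(F)_r$. Which graphs are avoidable for a given $F$? If vertices are colored instead of edges, then there is a simple answer:

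\begin{theorem}[Ne\v{s}et\v{r}il, R\"odl \cite{NRvertex}; Diskin, Hoshen, Krivelevich, Zhukovskii \cite{DHKZ}]\label{thm:vertex}
Let $B$ and $F$ be graphs with at least one edge. Then $B$ has a $2$-connected subgraph with no copy in $F$ if and only if, for every $r\in\N$, some $B$-free graph has a monochromatic copy of $F$ in every $r$-coloring of its vertices.
\end{theorem}

For edges, the best general results come from the girth Ramsey theorem. An \textit{$F$-forest} is a graph built from a copy of $F$ by repeatedly adding a copy that meets the current graph in at most one vertex, or in exactly one common edge and its ends.

\begin{theorem}[Reiher, R\"odl \cite{RR}; Reiher, R\"odl, Schacht \cite{RRS}]\label{thm:forest}
If every $F$-forest is $B$-free, then $B$ is avoidable for $F$. The converse holds when $F$ is a cycle or a balanced complete multipartite graph with at least two edges.
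\end{theorem}

(The converse is false in general. It is shown in \cite{RRS} that certain graphs $F$ have Ramsey graphs, for any number of colors, in which two copies of $F$ with a common edge always have a third common vertex.)
\medskip

One might hope to repair Theorem~\ref{thm:forest} with a more refined notion of forest, and so obtain an edge version of Theorem~\ref{thm:vertex}. We show that no algorithmically checkable condition can do this, even for one fixed graph $B$:

\begin{restatable}{theorem}{mainthm}\label{thm:main}
There are a bipartite graph $B$, containing a cycle, and an algorithm that constructs from each Turing machine $M$ a graph $F$, containing a cycle, such that the following hold.
\begin{enumerate}[\rm (a)]
\item If $M$ accepts infinitely many inputs, then for every $r\in\N$ there is a $B$-free graph $G$ with $G\to(F)_r$. The monochromatic copy can be required to be induced.
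\item If $M$ accepts finitely many inputs, then for some $r\in\N$ there is no $B$-free graph $G$ with $G\to(F)_r$.
\item If $M$ accepts no input, then there is no $B$-free graph $G$ with $G\to(F)_2$.
\end{enumerate}
\end{restatable}

(The graph $B$ is very large, and we make no attempt to reduce its size.) The proof exploits the fact that a forbidden subgraph can make a few vertices determine others. This is visible in the example from \cite{RRS}, and it is central to the work of Cherlin, Shelah, and Shi \cite{CSS} on universal graphs. We arrange for an edge to determine an arbitrarily long sequence of vertices, and we run a computation in the overlaps of such sequences. The Ramsey graphs in (a) are built by adapting the local modification method of Hubi\v{c}ka and Ne\v{s}et\v{r}il \cite{HN}.

\subsection{An application}
Call a pair $(B,F)$ of graphs an \textit{Erd\H{o}s--Hajnal pair} if $B$ is avoidable for $F$, and yet every $B$-free graph, finite or infinite, has an edge coloring with countably many colors and no monochromatic copy of $F$. (By compactness, allowing infinite graphs does not change the meaning of ``avoidable''.) Erd\H{o}s and Hajnal first expected that no such pair exists, but $(C_4,C_6)$ is one, and they asked for a characterization of all of them; see \cite{Erdos} and \cite[Problem~596]{Bloom}.

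There is a related question for a fixed number of colors. The \textit{generalized Folkman number} $f_r(F;B)$ is the least order of a $B$-free graph $G$ with $G\to(F)_r$, if there is one. The problem of when these numbers exist has been studied by Xu, Liang, and Radziszowski \cite{XLR}; see also \cite{HRV}.

Theorem~\ref{thm:main} determines the exact complexity of both problems. Recall that a set is $\Sigma^0_1$ if it is computably enumerable, and $\Pi^0_2$ if it has the form $\{x:\forall y\,\exists z\ P(x,y,z)\}$ with $P$ decidable. Completeness refers to computable many-one reductions.

\begin{restatable}{theorem}{appthm}\label{thm:app}
Let $B$ be the graph from Theorem~\ref{thm:main}.
\begin{enumerate}[\rm (a)]
\item The set of graphs $F$ such that $(B,F)$ is an Erd\H{o}s--Hajnal pair is $\Pi^0_2$-complete, and so is the set of graphs for which $B$ is avoidable.
\item For each $r\geq2$, the set of graphs $F$ such that $f_r(F;B)$ exists is $\Sigma^0_1$-complete. On this set, $f_r(F;B)$ is not bounded by any computable function of $|V(F)|$.
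\end{enumerate}
\end{restatable}

In particular, neither the Erd\H{o}s--Hajnal pairs nor the remaining pairs can be characterized by finite, mechanically verifiable certificates. It is in this sense that we settle the problem; the theorem does not address individual pairs such as $(K_4,K_3)$. Its short deduction from Theorem~\ref{thm:main} is given in the appendix.

\section{The main proof}

There are three ingredients: Ramsey structures that are locally forests (Lemma~\ref{lem:ramsey}), an encoding of computations (Lemmas~\ref{lem:color} and~\ref{lem:model}), and a translation into graphs. The first requires some terminology.

\begin{itemize}
\item A \textit{structure} is a finite set of \textit{points} with relations and partial functions of positive arity, named by the symbols of a finite language. A set of points is \textit{closed} if it contains every value that the functions take on tuples of its points. Closed sets, including the empty set, are regarded as \textit{substructures}, and an \textit{embedding} is an isomorphism onto a substructure. If two structures meet exactly in a common substructure, then their union is their \textit{free amalgam}; both are substructures of it. An \textit{ordered} structure also carries a linear order.

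\item A \textit{template} is an ordered structure with a nonempty collection of nonempty closed sets, called \textit{cells}. A finite set $\mc W$ of templates is \textit{$r$-forcing} if, whenever the order-isomorphism types of cells are colored with $r$ colors, some template has all its cells of one color.

\item Fix $\mc W$. A \textit{system} is a structure together with a nonempty set of embeddings of templates into it, called \textit{members}; the orders are ignored here. A member \textit{contains} the points of its image, and its \textit{cells} are the images of the cells of its template. A \textit{face} is a closed subset of a cell of a member. Two distinct points are \textit{linked} if some member contains both, and a \textit{clique} is a set of pairwise linked points. The system is \textit{$r$-Ramsey} if for every $r$-coloring of its cells, some member has all its cells of one color.

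\item \textit{Forests} are the systems defined recursively as follows. A structure isomorphic to a template, with that isomorphism as its only member, is a forest. If two forests meet exactly in a common substructure that is a face of each, then their free amalgam, with the members of both, is a forest.

\item A list of faces of a system is \textit{tame} if there is an injection from their union into a forest that maps each of them isomorphically onto a face. Otherwise it is \textit{wild}. A system is \textit{$n$-tame} if all lists of at most $n$ faces are tame.
\end{itemize}

Every system is $1$-tame. Suppose that two tame lists both include a face $s$, and that their unions meet exactly in $s$. Then the combined list is tame, since the two forests can be amalgamated along the images of $s$. We refer to this as \textit{gluing along $s$}.

\begin{lemma}\label{lem:forest}
In a forest, the graph of linked pairs is chordal, and every clique and every tuple in a relation is contained in a member. If $\varphi,\psi$ are distinct members, then their common points lie in one cell of $\varphi$.
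\end{lemma}

\begin{proof}
This is clear for a single member. Consider the amalgam of forests $T_1,T_2$ along a face $s$, and use induction. The first assertion is inherited because $s$ is a clique in both. For the second, we may assume that $\varphi$ comes from $T_1$ and $\psi$ from $T_2$. Their common points lie in $s$, and hence in a cell of some member $\varphi'$ of $T_1$. Either $\varphi'=\varphi$, or the inductive hypothesis applies to $\varphi,\varphi'$.
\end{proof}

We use two published theorems. The first is a Ramsey theorem for structures with functions.

\begin{theorem}[Evans, Hubi\v{c}ka, Ne\v{s}et\v{r}il \cite{EHN}]\label{thm:ehn}
Let $\mc K$ be a class of structures closed under isomorphisms, substructures and free amalgams. Let $r\in\N$, and let $A,Z$ be structures in $\mc K$ with arbitrary linear orders. Then there is a linearly ordered $Y\in\mc K$ such that, for every $r$-coloring of the substructures of $Y$ order-isomorphic to $A$, there is a substructure order-isomorphic to $Z$ inside which the coloring is constant.
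\end{theorem}

The second provides finite groups without short ``coset cycles''. For a set $\alpha$ of generators of a group $\Gamma$, let $\Gamma_\alpha$ be the subgroup that it generates. By a \textit{coset} we mean a set $a\Gamma_\alpha$ with $a\in\Gamma$.

\begin{theorem}[Otto \cite{Otto}]\label{thm:otto}
For every finite set $\Sigma$ and every $N\geq3$, there is a finite group $\Gamma$, generated by distinct involutions indexed by $\Sigma$, such that:
\begin{enumerate}[\rm (i)]
\item $\Gamma_\alpha\cap\Gamma_\beta=\Gamma_{\alpha\cap\beta}$ for all $\alpha,\beta\subseteq\Sigma$; and
\item for $3\leq l\leq N$, there are no cosets $(D_i:i\in\mathbb Z/l\mathbb Z)$ with $D_i\cap D_{i+1}\neq\varnothing$ and $D_{i-1}\cap D_i\cap D_{i+1}=\varnothing$ for all $i$.
\end{enumerate}
\end{theorem}

Our cells will overlap in many points, so the girth Ramsey theorem for linear hypergraphs \cite{RR} does not apply to them. The next lemma takes its place. The scheme of processing one label at a time, and the selection argument in \eqref{c:select}, are due to Hubi\v{c}ka and Ne\v{s}et\v{r}il \cite{HN}. We apply them to points instead of edges, with Otto's groups supplying the covers.

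\begin{lemma}\label{lem:ramsey}
If $\mc W$ is $r$-forcing, then for every $n\in\N$ there is an $r$-Ramsey, $n$-tame system.
\end{lemma}

\begin{proof}
Let $\kappa$ be the largest size of a cell. We start from the following system.

\claim{\label{c:base}There is an $r$-Ramsey system $Y$ in which every list of faces whose union is a clique is tame.}

Expand each template by two relations: a binary relation $J$ consisting of all pairs, and a $\kappa$-ary relation $J'$ consisting of all tuples, repetitions allowed, whose entries lie in a common cell. Cells that were order-isomorphic remain so. Let $\mc K$ be the class of structures in which the closure of every set $U$ with $U^2\subseteq J$ embeds into an expanded template. In a free amalgam, such a set $U$ lies on one side, so $\mc K$ satisfies the hypothesis of Theorem~\ref{thm:ehn}.

Let $Z$ be the disjoint union of the expanded templates, ordered consecutively. Applying Theorem~\ref{thm:ehn} once for each type of cell, we obtain an ordered $Y\in\mc K$ such that every $r$-coloring of its substructures admits a copy of $Z$ in which the color of a cell depends only on its type. Take as members all order-preserving embeddings of expanded templates, and forget $J$, $J'$ and the order. This system is $r$-Ramsey because $\mc W$ is $r$-forcing. If the union of some faces is a clique, then its closure embeds into an expanded template. The embedding preserves $J'$, so it takes these faces to faces. Hence \eqref{c:base} holds.
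\medskip

A \textit{labeling} of a system $X$ is a map $\rho:X\to Y$ such that $\rho\circ\varphi$ is a member of $Y$ for every member $\varphi$ of $X$. It maps faces isomorphically onto faces, and linked points to linked points. For $p\in Y$, a set $U\subseteq X$ is \textit{$p$-focused} if, whenever a point of $U$ has label $p$, the labels of all other points of $U$ are linked to $p$.

We construct labeled $r$-Ramsey $n$-tame systems by induction on $n$, starting with $Y$ for $n=1$. Let $X$ be such a system and let $p\in Y$. We first describe how to modify $X$ at $p$.

Call the points with label $p$ \textit{marks}. Each member contains at most one mark. Put two members in the same \textit{class} if they contain the same mark or if neither contains a mark, and let $q$ be the number of classes. A cell is \textit{shared} if it contains no mark but is a cell of a member that contains one. Let $I$ be the set of shared cells. Note that a cell outside $I$ occurs in only one class.

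Choose $L\in\N$ with $r^{|I|/L}(1-1/q)<1$. Apply Theorem~\ref{thm:otto} with $\Sigma=I\times[L]$ and $N=(n+2)\kappa$. For $x\in X$ and $a\in\Gamma$, let
$$\alpha(x)=\{(c,j)\in\Sigma:x\in c\}\qquad\text{and}\qquad x_a=(x,a\Gamma_{\alpha(x)}).$$
The sets $X_a=\{x_a:x\in X\}$ are the \textit{sheets}. Let $X^+$ be their union, and let $\pi(x_a)=x$.

\claim{\label{c:sheets}If $a\neq b$, then $\{x\in X:x_a=x_b\}$ is an intersection of one or more shared cells. Moreover, let $U\subseteq X^+$ with $|U|\leq N$, and join two points of $U$ if they lie in a common sheet. Then the resulting graph is chordal, and each of its complete subgraphs lies in a sheet.}

By (i), there is a least $\beta\subseteq\Sigma$ with $a^{-1}b\in\Gamma_\beta$, and $\beta\neq\varnothing$. We have $x_a=x_b$ exactly when $\beta\subseteq\alpha(x)$, which gives the first assertion. A point $(x,D)$ lies in $X_a$ exactly when $a\in D$, so an induced cycle of length at least four would contradict (ii). By (ii) again, three pairwise intersecting cosets have a common element. A nonempty intersection of two cosets is a coset by (i), so the same follows by induction for any number of pairwise intersecting cosets. Hence \eqref{c:sheets} holds.
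\medskip

Transport the structure of $X$ to every sheet. By \eqref{c:sheets}, two sheets meet in a set that is closed in both and on which they agree. So $X^+$ is a structure and every sheet is a substructure. Make $X^+$ a system by taking as members the lifts to all sheets of all members of $X$. Then $\rho\circ\pi$ is a labeling, $\pi$ maps faces isomorphically onto faces, and $X_a\cap X_b$ is a face whenever $a\neq b$. To \textit{shrink} a list is to replace each face by a closed subset of it.

\claim{\label{c:shrink}$X^+$ is $n$-tame. Every wild list of $n+1$ faces of $X^+$ can be shrunk to a list that lies in one sheet and whose image under $\pi$ is wild.}

Since $\pi$ is injective on each sheet, a wild list within a sheet has a wild image. So it suffices to show that if $2\leq j\leq n+1$ and $X^+$ is $(j-1)$-tame, then every wild list of $j$ faces can be shrunk to a wild list within a sheet. Both assertions then follow by induction on $j$, as $X$ is $n$-tame.

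Shrink the list as far as possible while keeping it wild, and suppose that its union $U$ lies in no sheet. The graph on $U$ from \eqref{c:sheets} is then chordal and not complete. An edge of a clique tree of this graph yields distinct maximal complete subgraphs, with vertex sets $Q_1,Q_2$, and sets $U_1\supseteq Q_1$ and $U_2\supseteq Q_2$ such that
$$U_1\cup U_2=U,\qquad U_1\cap U_2=Q_1\cap Q_2,$$
and every face in the list lies in $U_1$ or in $U_2$. Choose sheets $X_a\supseteq Q_1$ and $X_b\supseteq Q_2$. By maximality, $X_a\cap U=Q_1$ and $X_b\cap U=Q_2$. Thus $s=X_a\cap X_b$ is a face with $s\cap U=U_1\cap U_2$.

Split the list into the faces contained in $U_1$ and the others. Each part includes a face not contained in $s$. If both parts have at least two faces, then each part with $s$ added is tame, and gluing along $s$ gives a contradiction. So one part is a single face $c\not\subseteq s$, which meets the other faces only within $s$. By minimality, replacing $c$ with $c\cap s$ makes the list tame. Gluing this list to the tame list $(c,c\cap s)$ along $c\cap s$ again gives a contradiction. Hence \eqref{c:shrink} holds.

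\claim{\label{c:select}One can select a class for each $a\in\Gamma$ so that the system $X'$, obtained from $X^+$ by keeping in each sheet $X_a$ only the lifts of the selected class, is $r$-Ramsey.}

Given an $r$-coloring of $I$, call a class \textit{successful} if every extension of the coloring to all cells of $X$ makes a member of that class monochromatic. Some class is successful. Otherwise the extensions witnessing failure could be combined, since each cell outside $I$ occurs in only one class, and $X$ would not be $r$-Ramsey.

The lift of $c\in I$ to $X_a$ depends only on $a\Gamma_{\{c\}\times[L]}$, so shared cells have at most $|I||\Gamma|/L$ lifts in total. A coloring of these lifts induces a coloring of $I$ for each $a\in\Gamma$. Select the classes independently and uniformly at random. The probability that, for some coloring of the lifts, no $a$ receives a successful class is at most
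$$r^{|I||\Gamma|/L}(1-1/q)^{|\Gamma|}<1.$$
Fix a selection for which this does not happen. Any $r$-coloring of the cells of $X'$ extends to the cells of $X^+$, and a sheet with a successful class then contains a monochromatic member of $X'$. Hence \eqref{c:select} holds.

\claim{\label{c:focus}If $X'$ has a wild list of $n+1$ faces with union $U'$, then $X$ has a wild list of $n+1$ faces whose union is a $p$-focused subset of $\pi(U')$.}

Shrink the list into a sheet $X_a$ as in \eqref{c:shrink}, and take its image. Let $x_a,y_a\in U'$ be distinct, with $x$ a mark. It is enough to show that $y$ is linked to a mark. Both $x_a$ and $y_a$ lie in members of $X'$. Since $\alpha(x)=\varnothing$, the point $x_a$ lies in no other sheet, so the class selected at $a$ is the class of $x$. If $y_a$ lies in a member kept at $a$, then $y$ is linked to $x$. If not, then $y_a=y_b$ for some $b\neq a$. In that case $y$ lies in a shared cell by \eqref{c:sheets}, and so it is linked to a mark. Hence \eqref{c:focus} holds.
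\medskip

The system $X'$ is labeled, $r$-Ramsey and $n$-tame. We can therefore perform the modification successively at all points $p\in Y$. Suppose that the last system has a wild list of $n+1$ faces, and trace it back using \eqref{c:focus}. Being $p$-focused is preserved by subsets and by images under the maps $\pi$. So we arrive at a wild list in $X$ whose union $U$ is $p$-focused for every $p$. Then $\rho$ is injective on $U$ and $\rho(U)$ is a clique, so the list is tame by \eqref{c:base}. This contradiction shows that the last system is $(n+1)$-tame.
\end{proof}

We turn to computations. A \textit{counter machine} has a finite set $Q$ of states, $k$ counters holding nonnegative integers, and a transition function $\delta:Q\times2^{[k]}\to Q\times\{-1,0,1\}^k$. If the state is $q$, the set of counters equal to zero is $Z$, and $\delta(q,Z)=(q^+,d_1,\ldots,d_k)$, then the next state is $q^+$ and $d_c$ is added to counter $c$. We require $d_c\geq0$ for $c\in Z$. One state is the \textit{bell}, and the machine \textit{rings} whenever it is in that state.

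Counter machines can simulate Turing machines \cite{Minsky}. By interleaving the simulations on all inputs, we may fix a counter machine that, when started with counters $(m,0,\ldots,0)$, rings exactly once for each input accepted by the $m$th Turing machine. For a given $m\in\N$, it is convenient to start the machine at time $m$. For $t\geq m$, let $q(t)$ be the state and $n_c(t)$ the value of counter $c$ at time $t$, and put
$$p_c(t)=2t-n_c(t).$$
Then $p_c(t+1)=p_c(t)+2-d_c$. So $p_c$ is strictly increasing, and $0\leq p_c(t)\leq2t$, with $p_c(t)=2t$ exactly when counter $c$ is zero.

The following definitions do not depend on $m$.

\begin{itemize}
\item A \textit{configuration} is a finite set of \textit{elements} with a set of \textit{facts}. A fact is a symbol followed by a tuple of distinct elements. For now there are three forms:
$$C(a,b,u,v,x),\qquad S(u,x,y,s),\qquad R(v,y,z).$$
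Here $s$ stands for a tuple of \textit{side entries}, namely $s(q)$ for $q\in Q$, and $s(c,0),s(c,1)$ for $c\in[k]$. A fact \textit{begins with} the pair of its first two entries. A configuration \textit{contains} another if there is an injection from the second to the first that takes facts to facts.

\item Let $\Pi=\{00,01,10,11,22\}$. A configuration is \textit{rooted} if it has eighteen distinct designated elements, the \textit{roots}
$$a_{ij},\,b_{ij}\ \ (ij\in\Pi),\qquad u_0,u_1,u_2,\qquad v_0,v_1,v_2,\qquad x_0,x_1.$$
Containment between rooted configurations must respect the roots. We write $f_{ij}$ for $C(a_{ij},b_{ij},u_i,v_j,x_{|i-j|})$.

\item In a rooted configuration, a \textit{snapshot} is a tuple $\sigma=(x,y,s,s')$ such that $S(u_0,x,y,s)$ and $S(u_1,x,y,s')$ are facts. It \textit{shows} a state $q$ if $s(q)=s'(q)$, and we put $Z(\sigma)=\{c:s(c,0)=s'(c,0)\}$. A snapshot $\hat\sigma=(\hat x,\hat y,\hat s,\hat s')$ \textit{follows} $\sigma$ if $R(v_0,y,\hat x)$ is a fact. A \textit{$c$-step} leads from $s'(c,0)$ to $s'(c,1)$ for some snapshot $\sigma$, or from $s'(c,1)$ to $\hat s'(c,0)$ for some snapshots $\sigma,\hat\sigma$ where $\hat\sigma$ follows $\sigma$.
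\end{itemize}

A rooted configuration is \textit{lawful} if the following hold for all snapshots $\sigma=(x,y,s,s')$ and $\hat\sigma=(\hat x,\hat y,\hat s,\hat s')$. (The first two rules do not involve snapshots, and are required unconditionally.)

\begin{enumerate}[(L1)]
\item For $ij\in\Pi$, no $C$-fact other than $f_{ij}$ begins with $(a_{ij},b_{ij})$ or $(b_{ij},a_{ij})$.
\item If there are $S$-facts beginning with $(u_0,w)$ and with $(u_1,w)$, then all $S$-facts beginning with $(u_0,w)$, $(u_1,w)$ or $(u_2,w)$ have the same third entry.
\item If $x\neq\hat x$, then $s'$ and $\hat s'$ have no common entry.
\item If $R(v_i,y,z)$ is a fact, then $z\neq x_0$.
\item If $R(v_i,y,z)$ and $R(v_j,y,z')$ are facts with $i\leq j$ and $z\neq z'$, then $(i,j)=(0,1)$, the snapshot $\sigma$ shows no state other than the bell, no $R$-fact begins with $(v_2,y)$, and no $S$-fact begins with $(u_0,z)$.
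\item Suppose that $\hat\sigma$ follows $\sigma$, that $\sigma$ shows $q$, and that $\delta(q,Z(\sigma))=(q^+,d_1,\ldots,d_k)$. Then $\hat\sigma$ shows $q^+$, and for each $c$, every sequence of $2-d_c$ consecutive $c$-steps from $s(c,0)$ ends at $\hat s(c,0)$.
\end{enumerate}

Every violation of a rule is witnessed by at most twenty facts, and it remains a violation when elements and facts are added. So there are finitely many rooted configurations $O_1,\ldots,O_\nu$ such that a rooted configuration is lawful if and only if it contains none of them. We choose them so that each of their elements is a root or occurs in a fact.

Now fix $m\in\N$. For $t\geq m$, a \textit{run of length $t$} is a sequence of snapshots $\sigma_h=(x_h,y_h,s_h,s'_h)$, for $0\leq h\leq t$, with the following properties, where we write $e_c(2h+\varepsilon)=s'_h(c,\varepsilon)$ for $\varepsilon\in\{0,1\}$:
\begin{itemize}
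\item $x_0,\ldots,x_t$ are distinct, and $x_0,x_1$ are the roots with those names;
\item $R(v_0,y_h,x_{h+1})$ and $R(v_1,y_h,x_{h+1})$ are facts for $0\leq h<t$; and
\item for $m\leq h\leq t$, the snapshot $\sigma_h$ shows $q(h)$, and $s_h(c,0)=e_c(p_c(h))$ for every $c$.
\end{itemize}
(Informally, $e_c$ is a ruler, and $s_h(c,0)$ is a pointer that lags behind $e_c(2h)$ by the value of counter $c$.) Let $\mathsf K_t$ be the rooted configuration formed by the five facts $f_{ij}$ and the facts of a run of length $t$, with no coincidences between elements except those required by the third property.

A \textit{$(u,v)$-move} leads from $x$ to $z$ if there are facts $S(u,x,y,s)$ and $R(v,y,z)$. The \textit{weight} of a fact $C(a,b,u,v,x)$ is the number of elements reachable from $x$ by zero or more $(u,v)$-moves. Weights do not depend on any choice of roots, and they will give the colorings for (b) and (c).

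\begin{lemma}\label{lem:color}
Suppose that the machine rings only finitely often. Let $L=\tau+2$ if it rings for the last time at time $\tau$, and let $L=0$ if it never rings. In every lawful configuration containing $\mathsf K_m$, two of the facts $f_{ij}$ have weights that either differ by exactly one, or are distinct and at most $L$.
\end{lemma}

\begin{proof}
Take a run of maximum length $t\geq m$, and let $P=\{x_0,\ldots,x_t\}$. Let $P_{ij}$ be the set counted by the weight of $f_{ij}$. By (L2), every $(u_i,v_j)$-move from $x_h$ passes through $y_h$. If $h<t$, then by (L5) such a move ends at $x_{h+1}$, and it exists when $i,j\in\{0,1\}$.

If for some $j\in\{0,1\}$ no $R$-fact begins with $(v_j,y_t)$, then $P_{0j}$ and $P_{1j}$ are $P$ and $P\setminus\{x_0\}$ in some order, and we are done. So there are facts $R(v_0,y_t,z_0)$ and $R(v_1,y_t,z_1)$. By (L5) and (L4), each of $z_0,z_1$ is uniquely determined and differs from $x_0$.

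Suppose that $z_0\neq z_1$. By (L5), the machine rings at time $t$, so $t+2\leq L$. Also by (L5), no $S$-fact begins with $(u_0,z_0)$ and no $R$-fact begins with $(v_2,y_t)$. It follows that $z_0\notin P$, that $P_{00}=P\cup\{z_0\}$, and that $P_{22}\subseteq P$. Thus $|P_{22}|<|P_{00}|\leq L$, as required.

We may now assume that $z_0=z_1=z$. If $z\in P$, then $P_{00}=P$ and $P_{01}=P\setminus\{x_0\}$. If $z\notin P$ and for some $i\in\{0,1\}$ no $S$-fact begins with $(u_i,z)$, then $P_{i0}$ and $P_{i1}$ are $P\cup\{z\}$ and $(P\cup\{z\})\setminus\{x_0\}$ in some order. In both cases we are done.

In the remaining case, (L2) gives a snapshot $\sigma_{t+1}$ with $x_{t+1}=z\notin P$, and it follows $\sigma_t$. For each $c$, the elements $e_c(0),\ldots,e_c(2t+3)$ are distinct by (L3), and a $c$-step leads from each to the next. Hence $Z(\sigma_t)$ is the set of counters that are zero at time $t$. By (L6), $\sigma_{t+1}$ shows $q(t+1)$, and
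$$s_{t+1}(c,0)=e_c(p_c(t)+2-d_c)=e_c(p_c(t+1)).$$
This is a run of length $t+1$, contrary to the choice of $t$.
\end{proof}

When the machine rings, the four paths that follow a run may separate, and then their lengths can be made equal. To state this, for $l\in\N$ let $\mathsf A_l$ be the configuration with facts
$$C(a,b,u,v,\xi_0),\qquad S(u,\xi_h,\eta_h,s_h),\qquad R(v,\eta_h,\xi_{h+1})\qquad(0\leq h<l)$$
and no further coincidences. Order it by
$$u<v<\xi_0<\cdots<\xi_l<\eta_0<\cdots<\eta_{l-1}<\text{side entries}<a<b.$$
The side entries are sorted first by \textit{track}, then by $h$, and then by $\varepsilon$. Here the track of $s_h(q)$ is $q$, the track of $s_h(c,\varepsilon)$ is $c$, and the tracks have some fixed order.

\begin{lemma}\label{lem:model}
Suppose that the machine rings at times $\tau'<\tau$. Then there is a linearly ordered lawful configuration $\mathsf K$ containing $\mathsf K_m$, in which each fact is determined by its symbol and its first two entries, and which has subsets $A_{ij}$, for $ij\in\Pi$, such that:
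\begin{itemize}
\item a fact whose first two entries lie in $A_{ij}$ has all its entries in $A_{ij}$; and
\item $A_{ij}$ is order-isomorphic to $\mathsf A_{\tau'+1}$ if $ij=22$, and to $\mathsf A_{\tau+1}$ otherwise. Its elements $a_{ij},b_{ij},u_i,v_j$ correspond to $a,b,u,v$, and it has no other roots except possibly $x_0,x_1$.
\end{itemize}
\end{lemma}

\begin{proof}
Add to $\mathsf K_\tau$ the facts
\begin{gather*}
R(v_0,y_\tau,z_0),\qquad S(u_1,z_0,w_0,s'_{\tau+1}),\qquad R(v_0,w_0,z'_0),\\
R(v_1,y_\tau,z_1),\qquad S(u_0,z_1,w_1,s_{\tau+1}),\qquad R(v_1,w_1,z'_1),\\
S(u_2,x_h,y_h,s''_h),\qquad R(v_2,y_h,x_{h+1})\qquad(0\leq h\leq\tau'),
\end{gather*}
where all newly named elements are new and distinct. Call the result $\mathsf K$. It contains $\mathsf K_m$, and its facts are determined by their symbols and first two entries.

The only snapshots of $\mathsf K$ are $\sigma_0,\ldots,\sigma_\tau$, and (L1)--(L4) are immediate. The hypothesis of (L5) occurs only for $\sigma_\tau$, with $z=z_0$ and $z'=z_1$. Its conclusion holds there because $q(\tau)$ is the bell and $\tau'<\tau$. For (L6), note that $\sigma_h$ shows no state if $h<m$. If $h\geq m$, then it shows only $q(h)$, and $Z(\sigma_h)$ is the set of counters that are zero at time $h$. Only $\sigma_{h+1}$ can follow $\sigma_h$, and a $c$-step from $e_c(n)$ can lead only to $e_c(n+1)$. So (L6) holds as well.

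Let $A_{ij}$ consist of the entries of $f_{ij}$ and of the facts used by the successive $(u_i,v_j)$-moves from $x_{|i-j|}$. These moves visit the following elements:
\begin{align*}
00&:\ x_0,\ldots,x_\tau,z_0; & 10&:\ x_1,\ldots,x_\tau,z_0,z'_0; & 22&:\ x_0,\ldots,x_{\tau'+1};\\
11&:\ x_0,\ldots,x_\tau,z_1; & 01&:\ x_1,\ldots,x_\tau,z_1,z'_1.
\end{align*}
In each case no $S$-fact begins with $u_i$ and the last element, so the first bullet holds. For each $i$, the side entries of the $S$-facts with first entry $u_i$ are all distinct, since each $p_c$ is injective. So $A_{ij}$ has the required isomorphism type.

It remains to order $\mathsf K$. For each track and each $i\in\{0,1,2\}$, list the side entries in that track of the $S$-facts with first entry $u_i$, sorted by $h$ and then by $\varepsilon$. The list for $i=2$ is disjoint from the other two. The lists for $i=0$ and $i=1$ put their common entries in the same order; for a counter track, this is because $p_c$ is increasing. So the three lists have a common linear extension. Now order $\mathsf K$ as follows: the $u_i$; the $v_j$; then $x_0,\ldots,x_\tau,z_0,z_1,z'_0,z'_1$; then $y_0,\ldots,y_\tau,w_0,w_1$; the tracks in turn; the $a_{ij}$; and the $b_{ij}$. This induces the required order on every $A_{ij}$.
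\end{proof}

It remains to enforce all the rules with a single forbidden graph. We restate the theorem:

\mainthm*

\begin{proof}
Introduce a fourth symbol $H$, with $18\nu$ entries; lawfulness ignores $H$-facts. Let $\mathsf B$ be the disjoint union of $O_1,\ldots,O_\nu$ together with one $H$-fact, which lists the roots of $O_1,\ldots,O_\nu$ in turn. A \textit{$j$-arm} is obtained from $\mathsf B$ by deleting the facts of $O_j$ and its non-root elements. We regard it as rooted at the roots of $O_j$.

Let $M$ be the $m$th Turing machine. Form the rooted configuration $\mathsf F$ from $\mathsf K_m$ by attaching, for every $j\in[\nu]$, as many $j$-arms as $\mathsf B$ has elements. The roots of each arm are identified with those of $\mathsf K_m$, and its other elements are new. Thus the $C$-, $S$- and $R$-facts of the arms involve no element of $\mathsf K_m$.

Number the four symbols $1,\ldots,4$, let $d$ be the largest number of entries in a fact, and let $D=d(d+1)$. A \textit{gadget} for a fact with symbol number $g$ and entries $t_1,\ldots,t_l$ is the following graph. Its \textit{block} is a complete bipartite graph, disjoint from the entries, with sides of sizes $3D-g$ and $D+g$. Each $t_i$ has exactly $i+1$ neighbors, all in the larger side, and these sets of neighbors are pairwise disjoint.

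Let $B$ be the graph consisting of the elements of $\mathsf B$ and one gadget for each fact, with all blocks new and disjoint. Then $B$ is bipartite, contains a cycle, has no isolated vertex, and does not depend on $m$. Construct $F$ from $\mathsf F$ in the same way, but with $|V(B)|$ gadgets for each fact, and add the five edges $a_{ij}b_{ij}$. Then $F$ contains a cycle and is computable from $m$. Note that every vertex of $F$ is adjacent to at most one element of $\mathsf F$.
\medskip

We first prove (b) and (c). Let $G$ be a $B$-free graph. Define a configuration $\mathsf G$ on $V(G)$ by including a fact whenever $G$ contains $|V(B)|$ gadgets for it with pairwise disjoint blocks.

\claim{\label{c:lawful}For every copy of $F$ in $G$, the configuration $\mathsf G$, rooted at the roots of that copy, contains $\mathsf K_m$ and is lawful.}

Certainly $\mathsf G$ contains $\mathsf F$. Suppose that it also contains some $O_j$. One of the $j$-arms avoids the non-root elements of this $O_j$, and together they show that $\mathsf G$ contains $\mathsf B$. Choose gadgets for the facts of $\mathsf B$ one at a time. At each stage, the elements of $\mathsf B$ and the blocks already chosen occupy fewer than $|V(B)|$ vertices, so some available block avoids them. We obtain a copy of $B$ in $G$, a contradiction. Hence \eqref{c:lawful} holds.
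\medskip

Suppose that $M$ accepts finitely many inputs, and let $L$ be as in Lemma~\ref{lem:color}. Give a $C$-fact of weight $w$ the color $w$ if $w\leq L$, and otherwise the color $L+1$ or $L+2$ according to the parity of $w$. For each edge $ab$ of $G$, choose a $C$-fact beginning with $(a,b)$ or $(b,a)$ and use its color; if there is none, use $L+1$. In any copy of $F$, the edge $a_{ij}b_{ij}$ gets the color of $f_{ij}$, by \eqref{c:lawful} and (L1). By Lemma~\ref{lem:color}, two of these five edges have different colors. So $G\not\to(F)_{L+2}$. This proves (b), and also (c), where $L=0$.
\medskip

We now prove (a). Given $r$, choose $r+1$ times at which the machine rings. For each pair $\tau'<\tau$ of them, we build a template. Take $\mathsf K$ from Lemma~\ref{lem:model}, meeting $V(F)$ exactly in $\mathsf K_m$, and order the remaining vertices of $F$ after $\mathsf K$. For every edge $ab$ of a gadget of $F$, with $a<b$, attach a copy of $\mathsf A_{\tau+1}$ whose last two elements are $a,b$. Its other elements are new, and they are placed before $\mathsf K$.

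The template has one binary relation, consisting of the pairs $(a,b)$ with $a<b$ and $ab\in E(F)$. Call the facts of $\mathsf K$ and of the attached copies \textit{recorded}. For each of $C,S,R$ and each position after the second, the template has a binary partial function, which sends the first two entries of a recorded fact to its entry in that position. The facts of the arms are not recorded. The cells are the five sets $A_{ij}$ and the attached copies.

Every fact of an attached copy has a new element or a block vertex among its first two entries. Together with Lemma~\ref{lem:model}, this shows that the functions are well-defined and that the cells are closed. Every edge of $F$ lies in a cell, and each cell spans exactly one edge, formed by its last two points. So the type of a cell is determined by which $\mathsf A_l$ it is a copy of. By the pigeonhole principle, the set $\mc W$ of these $\binom{r+1}{2}$ templates is $r$-forcing. The construction also gives:

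\claim{\label{c:cells}Two distinct vertices of $F$ in a common cell are adjacent or both belong to $\mathsf K_m$. No cell contains both $u_0$ and $u_1$, and no vertex of $F$ has three neighbors in one cell.}

Apply Lemma~\ref{lem:ramsey} with $n=|E(B)|$, and let $G$ be the union of the images of $F$ under all members. These images are induced, since members are embeddings. An $r$-coloring of $E(G)$ gives each cell the color of its edge, so one of the images is monochromatic. We have to show that $G$ is $B$-free.

Suppose not. The edges of a copy of $B$ lie in at most $n$ cells, and these form a tame list. So there is a forest $T$ whose binary relation, viewed as a graph, contains a copy of $B$. We identify $B$ with this copy. Let $\mathsf T$ be the configuration on the points of $T$ whose facts are the images of the facts of $\mathsf F$ under the members of $T$.

\claim{\label{c:gadget}Every fact of $\mathsf B$ is a fact of $\mathsf T$.}

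Consider a fact of $\mathsf B$ with entries $t_1,\ldots,t_l$, and the block of its gadget in $B$. Adjacent points are linked, and the graph of linked pairs is chordal by Lemma~\ref{lem:forest}. So one side $U$ of the block is a clique, and it is contained in a member $\varphi$. For each $y$ on the other side, some member $\psi$ contains the clique $U\cup\{y\}$. If $\psi\neq\varphi$, then $U$ lies in a cell of $\psi$ and consists of neighbors of $y$, contrary to \eqref{c:cells}. So the whole block is a subgraph of $\varphi(F)$.

No two elements of $\mathsf F$ have a common neighbor in $F$, so each side of the block has at most one vertex in $\varphi(\mathsf F)$. The remaining vertices span a connected graph, and hence lie in a single block of $\varphi(F)$. An element has at most $d+1<D-1$ neighbors in that block, so in fact neither side has a vertex in $\varphi(\mathsf F)$. All blocks have $4D$ vertices. Therefore the two blocks coincide, and they have the same symbol and the same larger side.

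Each $t_i$ has two neighbors $y,y'$ in the larger side, and some member contains the clique $\{t_i,y,y'\}$. By \eqref{c:cells}, no cell of $\varphi$ contains both $y$ and $y'$, so this member is $\varphi$. Since $t_i$ is outside the block, it is an entry of the corresponding fact of $\varphi(\mathsf F)$, say the $j_i$th. Counting neighbors gives $j_i\geq i$. The numbers $j_1,\ldots,j_l\in[l]$ are distinct, so $j_i=i$ for all $i$. Hence \eqref{c:gadget} holds.
\medskip

In particular, the $H$-fact of $\mathsf B$ is the image, under some member $\varphi$, of the $H$-fact of a $j$-arm for some $j$. Identify the template of $\varphi$ with its image, let $\mathsf K$ be the configuration from which it was built, and root $\mathsf T$ at the roots of $\mathsf K$. By \eqref{c:gadget}, $\mathsf T$ contains $O_j$, so it is not lawful. We will transfer the violation to $\mathsf K$.

\claim{\label{c:pull}Let $f$ be a fact of $\mathsf T$. Suppose that $f$ is a $C$-fact beginning with two roots, or an $S$- or $R$-fact whose first entry is a root and whose second entry lies in $\varphi$. Then $f$ is a fact of $\mathsf K$.}

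Write $f=\psi(f')$, where $\psi$ is a member and $f'$ is a fact of $\mathsf F$. If $\psi=\varphi$, then $f'$ involves a root. If $\psi\neq\varphi$, then by Lemma~\ref{lem:forest} the first two entries of $f'$ lie in a common cell, and so they belong to $\mathsf K_m$ by \eqref{c:cells}; recall that adjacent elements are roots. In either case $f'$ is not a fact of an arm, so it is recorded. Thus the later entries of $f$ are the values of the appropriate functions of $T$ at its first two entries. Since $\varphi$ is an embedding, $f$ is a recorded fact of the template of $\varphi$. It does not belong to an attached copy, because the $S$- and $R$-facts of such a copy have a new first entry, and its $C$-fact begins with an edge of a gadget. Hence \eqref{c:pull} holds.
\medskip

Suppose that $\mathsf T$ has $S$-facts beginning with $(u_0,x)$ and with $(u_1,x)$. Then $\{u_0,u_1,x\}$ is a clique, so some member contains it. By \eqref{c:cells} and Lemma~\ref{lem:forest}, this member is $\varphi$. So by \eqref{c:pull}, all $S$-facts of $\mathsf T$ beginning with $(u_i,x)$ belong to $\mathsf K$. In particular, every snapshot $(x,y,s,s')$ of $\mathsf T$ is a snapshot of $\mathsf K$. Two further applications of \eqref{c:pull} show that every fact $R(v_i,y,z)$ of $\mathsf T$ belongs to $\mathsf K$, and then that every $S$-fact beginning with $(u_0,z)$ does too. The $C$-facts mentioned in (L1) are covered by \eqref{c:pull} directly.

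These are all the facts that can take part in a violation of (L1)--(L6). So $\mathsf K$ is not lawful, contrary to Lemma~\ref{lem:model}. Therefore $G$ is $B$-free, and (a) follows.
\end{proof}

\section*{Appendix: Proof of Theorem~\ref{thm:app}}

We need one result about infinite graphs.

\setcounter{theorem}{0}
\renewcommand{\thetheorem}{A.\arabic{theorem}}
\begin{theorem}[Erd\H{o}s, Hajnal \cite{EH}]\label{thm:eh}
Let $n\in\N$. Every $K_{n,n}$-free graph, of any cardinality, has a well-ordering in which each vertex has finitely many earlier neighbors.
\end{theorem}

Here is the statement to be proved:

\appthm*

\begin{proof}
A \textit{star forest} is a graph whose components are stars or single vertices. The condition on countably many colors takes a simple form:

\claim{\label{c:countable}A graph $F$ is not a star forest if and only if every $B$-free graph, of any cardinality, has a countable edge coloring with no monochromatic copy of $F$.}

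Since $B$ is bipartite, a $B$-free graph has a well-ordering as in Theorem~\ref{thm:eh}. Give color $i$ to the edge from each vertex to its $i$th earlier neighbor. Each color class is acyclic, because the last vertex of a cycle has two earlier neighbors on it. Root each component of each class, and split the edges according to the parity of their distance from the root. This partitions the edges into countably many star forests, which gives one direction. Conversely, the disjoint union of uncountably many uncountable stars is $B$-free, since $B$ contains a cycle. Every countable coloring of its edges has infinitely many disjoint infinite stars of one color, and so it has a monochromatic copy of every finite star forest. Hence \eqref{c:countable} holds.
\medskip

For given $G$, $F$ and $r$, it is decidable whether $G$ is $B$-free and $G\to(F)_r$. With \eqref{c:countable}, this shows that the sets in (a) are $\Pi^0_2$ and that the set in (b) is $\Sigma^0_1$.

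Let $F_M$ be the graph that Theorem~\ref{thm:main} constructs from $M$. It contains a cycle. So by \eqref{c:countable} and Theorem~\ref{thm:main}, the following are equivalent: $(B,F_M)$ is an Erd\H{o}s--Hajnal pair; $B$ is avoidable for $F_M$; and $M$ accepts infinitely many inputs. The last property is $\Pi^0_2$-complete \cite{Soare}, and (a) follows.

For (b), given $M$, let $M'$ be the machine that ignores its input, simulates $M$ on the empty tape, and accepts if $M$ halts. Then $M'$ accepts either all inputs or none. By Theorem~\ref{thm:main}, $f_r(F_{M'};B)$ exists if and only if $M$ halts on the empty tape, and this is a $\Sigma^0_1$-complete property. Finally, a computable upper bound on $f_r(F;B)$ would let us decide its existence by checking finitely many graphs.
\end{proof}

\end{document}
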